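\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,float,geometry}
\floatstyle{ruled}\newfloat{algorithm}{t}{loa}\floatname{algorithm}{Algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\E}{\operatorname{E}}

\title{Graph Sparsification by Local Conductance\\ in Convex Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sampling edges by connectivity preserves cuts, and sampling them by effective conductance
preserves the Laplacian quadratic form. We show that these are two instances of one theorem.
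In any undirected network whose edge energies are convex and grow polynomially, sampling each edge
in inverse proportion to its local conductance preserves the energy up to a factor
$1\pm\eps$. For subquadratic growth the oversampling factor is $O(\eps^{-2}\log^{2+\gamma}n)$, for
any fixed $\gamma>0$. The analogous statement for general matrices is false by a polynomial factor.
We also sparsify minimum-cost flow: every network with polynomially bounded capacities and lengths has a reweighted subgraph with
$\tilde O(n^{1+1/h}/\eps^2)$ edges such that flows can be moved between the two, in either direction,
with congestion $1+\eps$ and a factor $O(h)$ in cost.
Both results rest on an extension of Karger's cut-counting theorem from cuts to potentials.
\end{abstract}

\section{Introduction}

The simplest way to sparsify a graph is to keep each edge independently with some probability and
to scale up the edges that survive. Karger \cite{Karger} analyzed uniform probabilities.
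Bencz\'ur and Karger \cite{BK} used edge strengths and obtained cut sparsifiers with
$O(n\log n/\eps^2)$ edges. Spielman and Srivastava \cite{SS} used effective conductances and
obtained spectral sparsifiers of the same size. Correlated choices give $O(n/\eps^2)$ edges
\cite{BSS}.

Fung and Harvey \cite{FH}, and independently Hariharan and Panigrahi (see \cite{FHHP}), proved that
for cuts it is enough to sample in inverse proportion to edge connectivity, with oversampling
$O(\log^2n/\eps^2)$. This is the most aggressive rule that could work. An edge sampled at a much
lower rate would, by itself, overload the smallest cut containing it. For the quadratic form,
effective conductance is extremal in the same sense. In both cases the rate is the
\emph{sensitivity} of the edge, the largest share of the objective that the edge can ever account for.

It is not a general principle that sensitivities suffice. To preserve $\|Ax\|_p^p$ for a matrix
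$A$ with $d$ columns and $1\le p<2$, one may sample rows by Lewis weights \cite{BLM,CP}, or by
sensitivities inflated by $d^{1-p/2}$ (see \cite{WY}). Munteanu and Omlor \cite{MO} showed that this
polynomial loss is necessary for pure sensitivity sampling, and avoided it by adding $\ell_2$
leverage scores to the probabilities. Even for graphs those scores can exceed the $\ell_1$
sensitivities by a factor $\Omega(n)$ \cite[App.~A]{FH}. Sparsifiers for more general
losses, with other sampling weights, appear in \cite{JLLS}.

So the theorem of Fung and Harvey says something special about graphs. Its proof uses Mader's
splitting-off theorem, which concerns cuts, while the spectral proof uses matrix concentration,
which concerns quadratic forms. This leaves three questions.
\begin{itemize}
\item Does the extremal sampling rule work between $p=1$ and $p=2$, and for other convex energies?
\item Which property of graphs makes it work?
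\item Can sampling preserve the \emph{cost} of a flow as well as its feasibility?
\end{itemize}
We answer the first and third questions positively. Our answer to the second is that a
low-energy family of potentials cannot oscillate freely on many highly conductive edges.

\subsection{Notation}

Let $G=(V,E)$ be a loopless multigraph with $n=|V|\ge3$ and $m=|E|\le\poly(n)$, and let
$1/\poly(n)\le\eps\le1/2$. A \emph{potential} is a vector $x\in\bR^V$. We orient each edge $e=uv$
arbitrarily and write $\nabla_ex=x_u-x_v$. We write $t_+=\max\{t,0\}$.

An \emph{edge function} is a convex function $\phi:[0,\infty)\to[0,\infty)$ with $\phi(0)=0$.
Such a function is nondecreasing and superadditive. An \emph{energy} is a finite sum
\[
\cE(x)=\sum_e\phi_e(|\nabla_ex|)
\]
of edge functions over the edges of some multigraph on $V$. Energies are convex and even.
An edge function has \emph{growth $p$} if it is not identically zero and
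$\phi(\lambda t)\le\lambda^p\phi(t)$ for all $\lambda\ge1$ and $t\ge0$. It is then a continuous
increasing bijection of $[0,\infty)$. For example, $t^p$ has growth $p$ and the Huber loss has growth $2$.

The \emph{local conductance} of an edge $e$ is the reciprocal of its sensitivity,
\[
k_e=\inf\big\{\,\cE(x)/\phi_e(|\nabla_ex|)\;:\;\nabla_ex\ne0\,\big\}.
\]
In an unweighted graph, $k_e$ is the edge connectivity when $\phi(t)=t$ and the effective
conductance when $\phi(t)=t^2$. The dependence of our bounds on $\eps$ is
\[
\Theta_p(\eps)=\eps^{-2}\ \ (1\le p<2),\qquad
\Theta_2(\eps)=\eps^{-2}\log(2/\eps),\qquad
\Theta_p(\eps)=\eps^{-p}\ \ (p>2).
\]
``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. Constants
may depend on $c$, on the fixed parameters $p\ge1$ and $\gamma\in(0,1)$, and on the degrees of the
polynomials written $\poly(n)$.

\subsection{Our results}

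\begin{algorithm}
\textbf{procedure} Sample($E$, $\kappa$, $\rho$)\\
\textbf{input:} edges $E$, conductance estimates $\kappa_e>0$, an oversampling factor $\rho$\\
\textbf{output:} multipliers $w:E\to\bR_+$\\
For each $e\in E$ independently\\
\hspace*{1.5em} Let $q_e=\min\{1,\rho/\kappa_e\}$\\
\hspace*{1.5em} Set $w_e=1/q_e$ with probability $q_e$, and $w_e=0$ otherwise\\
Return $w$
\caption{Independent sampling by conductance estimates.}\label{alg:sample}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $\cE$ be an energy on $G$ whose edge functions have growth $p$. Let $\kappa_e\le k_e$ for every
$e$, and let $\rho\ge C\,\Theta_p(\eps)\log^{2+\gamma}n$ for a sufficiently large constant $C$.
Fix a range $0<L_0\le L_1\le2^{\poly(n)}L_0$. With high probability, the output of
Algorithm~\ref{alg:sample} satisfies
\begin{equation}\label{eq:main}
\Big|\sum_ew_e\phi_e(|\nabla_ex|)-\cE(x)\Big|\le\eps\,\cE(x)
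\end{equation}
for every $x$ with $L_0\le\cE(x)\le L_1$. If $\phi_e(t)=u_et^p$ with weights $u_e>0$, then
\eqref{eq:main} holds for every $x$.
\end{theorem}

The theorem is proved in Sections~\ref{sec:sampling} and~\ref{sec:counting}. The edge functions may
all be different. Two corollaries bound the number of edges kept; they are proved in
Section~\ref{sec:size}.

\begin{corollary}\label{cor:p}
Let $\phi_e(t)=u_et^p$ with $1\le p<2$. Sampling with $\kappa_e=k_e$ keeps
$O(n\log^{2+\gamma}n/\eps^2)$ edges in expectation, and with high probability \eqref{eq:main} holds for all $x$.
\end{corollary}

\begin{corollary}\label{cor:phi}
For any $p$ and any weights $u_e>0$, one can compute in polynomial time estimates $\kappa_e$ with
$\sum_e1/\kappa_e=O(n\log^pn)$ that satisfy $\kappa_e\le k_e$ for every energy
$\sum_eu_e\phi(|\nabla_ex|)$ in which $\phi$ has growth $p$.
\end{corollary}

Our second result concerns minimum-cost flow, whose edge functions $(t-\ell_e)_+$ have no finite
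growth exponent. Give the edges capacities $u_e$ and lengths $\ell_e$. For a demand vector
$b\in\bR^V$, let $\cost_u(b)$ be the least value of $\sum_e\ell_e|f_e|$ over flows $f$ with net
outflow $b$ and $|f_e|\le u_e$. It is infinite if there is no such flow.

\begin{theorem}\label{thm:flow}
Let the capacities and lengths be positive integers bounded by $\poly(n)$, and let $h\ge1$ be an
integer. A randomized polynomial-time algorithm finds new capacities $w:E\to\bR_+$, supported on
$O(n^{1+1/h}\log^7n/\eps^2)$ edges in expectation, such that with high probability
\[
\cost_{(1+\eps)w}(b)\le\beta\cost_u(b)
\quad\text{and}\quad
\cost_{(1+\eps)u}(b)\le\beta\cost_w(b)
\qquad\text{for all }b,
\]
where $\beta=O(h)$ does not depend on $\eps$.
\end{theorem}

Ignoring costs, this says that $w$ is a cut sparsifier. For very small demands it says that the
support of $w$ is a $\beta$-spanner. The theorem is stronger than those two properties together,
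since one flow must respect the capacities and be short. In fact the same $w$ approximates all
convex energies at once (Corollary~\ref{cor:universal}).

The closest earlier notion we know is the low-congestion spanner of Chuzhoy and Parter \cite{ChP},
a subgraph into which the edges of $G$ embed along short paths. That notion handles many
commodities, but it does not aim at congestion $1+\eps$. Length-constrained expander
decompositions \cite{HRG} might give another route to Theorem~\ref{thm:flow}.

\paragraph{Counting low-energy potentials.}
Karger's theorem \cite{KS} bounds the number of cuts within a factor $\alpha$ of the minimum by
$n^{2\alpha}$. The version in \cite{FH,FHHP} counts the traces of small cuts on a set of highly
connected edges. We need the following analogue for potentials. It assumes no growth condition.

\begin{theorem}\label{thm:count}
Let $\cR$ be an energy, $B$ a set of at most $m$ edges, and $K>0$. Suppose each $e\in B$ has a
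threshold $\tau_e>0$ such that
\begin{equation}\label{eq:heavy}
|\nabla_ex|\ge\tau_e\quad\Longrightarrow\quad\cR(x)\ge K .
\end{equation}
Then for every $\alpha\ge1$ there is a set $N$ of potentials with
$\ln|N|=O(\alpha\log^{1+\gamma}(2m\alpha))$ and the following property. For each $x$ with
$\cR(x)\le\alpha K$, some $y\in N$ has $|\nabla_e(x-y)|\le C_1\tau_e$ for all $e\in B$.
Here $C_1\ge1$ depends only on $\gamma$.
\end{theorem}

\subsection{Limits of sparsification}

The rates in Theorem~\ref{thm:main} are optimal up to the factor $\rho$. Suppose an edge with
$q_e<1/(2k_e)$ is ever kept. Then its contribution alone exceeds $2\cE(x)$ for some $x$.
The theorem fails by a polynomial factor for directed graphs and for hypergraphs, and the stretch
in Theorem~\ref{thm:flow} is optimal up to a constant factor. Appendix~\ref{app:limits} gives the examples.

Our results fall short of optimal in several ways. Theorem~\ref{thm:main} does not improve the two
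classical cases: it loses a factor $\log^\gamma n$ against \cite{FH} at $p=1$, and somewhat more than
a logarithm against \cite{SS} at $p=2$. We do not obtain oversampling $O(\log n/\eps^2)$ for any $p$.
Theorem~\ref{thm:flow} concerns a single commodity, and the constant in its stretch is large.

\section{Sparsifiers by independent sampling}\label{sec:sampling}

Both main theorems follow from the statement below. It generalizes Theorem~\ref{thm:main} in two
directions. Conductance is measured in a reference energy $\cR$, which need not be the one being
sampled. Also, each edge may have a slack $r_e\ge0$ below which nothing is assumed. For $a\ge0$ put
\[
\Phi_a(x)=\sum_{e\in E}\phi_e\big((|\nabla_ex|-ar_e)_+\big),\qquad
\tilde\Phi_a(x)=\sum_{e\in E}w_e\,\phi_e\big((|\nabla_ex|-ar_e)_+\big).
\]

\begin{theorem}\label{thm:tech}
There is a constant $A\ge2$, depending only on $\gamma$, with the following property. Let $\cR$ be
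an energy, let each $\phi_e$ have growth $p$, and suppose that
\begin{equation}\label{eq:hyp}
\kappa_e\,\phi_e\big((|\nabla_ex|-r_e)_+\big)\le\cR(x)\qquad\text{for all $e\in E$ and all }x.
\end{equation}
Let $\rho\ge C\,\Theta_p(\eps)\log^{2+\gamma}n$ and fix $L>0$. With high probability, every $x$ with
$\cR(x)\le L$ satisfies
\begin{equation}\label{eq:tech}
\tilde\Phi_A(x)\le(1+\eps)\Phi_1(x)+\eps L
\quad\text{and}\quad
\Phi_A(x)\le(1+\eps)\tilde\Phi_1(x)+\eps L .
\end{equation}
\end{theorem}

An edge with $q_e=1$ contributes at least as much to the right side of each inequality as to the
left. We may therefore delete such edges, and assume that $q_e=\rho/\kappa_e$ and $\kappa_e\ge\rho\ge1$.

The proof is a chaining argument, in the tradition of \cite{BLM}. We approximate each
$|\nabla_ex|$ from below by an increasing sequence of estimates. The early estimates are coarse, so
there are few possibilities for them. The later ones change little, so the changes are well concentrated.

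\subsection{The estimates}

Put $D=4C_1+1$ and $A=2D$. Choose $\delta\in(0,1)$, a constant multiple of $\eps$, with
$(1+3D\delta)^p\le1+\eps/8$. Let $J$ be the least integer with $m(4D/\delta)^p2^{-J}\le\eps/8$, so
that $J=O(\log n)$. For $0\le j\le J$ define $s_{e,j}$ by
\[
\kappa_e\,\phi_e(s_{e,j})=2^{-j}L .
\]
The growth condition and convexity give, respectively,
\begin{equation}\label{eq:ratio}
2^{1/p}s_{e,j}\le s_{e,j-1}\le2s_{e,j}.
\end{equation}

Let $B_j=\{e:s_{e,j}\ge r_e\}$. If $e\in B_j$ and $|\nabla_ex|\ge2s_{e,j}$, then
$\cR(x)\ge2^{-j}L$ by \eqref{eq:hyp}. So Theorem~\ref{thm:count} applies to $B_j$ with
$\tau_e=2s_{e,j}$, $K=2^{-j}L$ and $\alpha=2^j$. It gives a set $N_j$ with
$\ln|N_j|=O(2^j\log^{1+\gamma}n)$. For each $x$ with $\cR(x)\le L$, fix $x^j\in N_j$ such that
\[
|\nabla_e(x-x^j)|\le2C_1s_{e,j}\qquad\text{for all }e\in B_j .
\]

Define estimates $a_{e,j}=a_{e,j}(x)$, starting from $a_{e,-1}=0$. Call $e$ \emph{active at step $j$} if
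$s_{e,j}\ge\max\{r_e,\delta a_{e,j-1}\}$, and put
\[
a_{e,j}=\begin{cases}
\max\big\{a_{e,j-1},\ |\nabla_ex^j|-(2C_1+1)s_{e,j}\big\}&\text{if $e$ is active at step $j$},\\
a_{e,j-1}&\text{otherwise.}
\end{cases}
\]
The vector $(a_{e,j})_e$ is determined by $x^0,\dots,x^j$. Since $s_{e,j}$ decreases and $a_{e,j}$
does not, the steps at which $e$ is active form an initial segment.

In the next two claims we fix $e$, drop it from the notation, and write $t=|\nabla_ex|$.

\begin{claim}\label{clm:est}
For all $j$ we have $a_j\le(t-r)_+$. At every active step,
\begin{equation}\label{eq:step}
a_j-a_{j-1}\le2Ds_j\qquad\text{and}\qquad a_j\le3Ds_j/\delta .
\end{equation}
Finally, $\phi((t-Ar)_+)\le(1+\eps/8)\,\phi(a_J)+\eps L/(8m\kappa)$.
\end{claim}

\begin{proof}
At an active step, $|\nabla_ex^j|-(2C_1+1)s_j$ lies between $t-Ds_j$ and $t-s_j\le t-r$.
This proves the first assertion, and shows that $a_j\ge t-Ds_j$ at active steps.

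By \eqref{eq:hyp} we have $(t-r)_+\le s_0$, so $a_0\le s_0$. At an active step $j\ge1$, step $j-1$ was also
active, so $a_j-a_{j-1}\le t-a_{j-1}\le Ds_{j-1}\le2Ds_j$. Together with $a_{j-1}\le s_j/\delta$,
this gives \eqref{eq:step}.

For the last assertion there are three cases. If no step is active, then $s_0<r$ and $t\le2r$. If the
last active step is $j<J$, then $s_{j+1}<\max\{r,\delta a_J\}$ and $t\le a_J+2Ds_{j+1}$. If step $J$
is active, then $t\le a_J+Ds_J$. In every case
\[
(t-Ar)_+\le(1+2D\delta)a_J+Ds_J .
\]
The right side is at most $(1+3D\delta)a_J$ when $s_J\le\delta a_J$, and at most $4Ds_J/\delta$
otherwise. Now apply the growth condition and the definitions of $\delta$ and $J$.
\end{proof}

Define the increments and their normalized sizes by
\[
\Delta_{e,j}=\phi_e(a_{e,j})-\phi_e(a_{e,j-1})\ge0,\qquad
z_{e,j}=\frac{\Delta_{e,j}}{\phi_e(s_{e,j})}=\frac{2^j\kappa_e\Delta_{e,j}}{L}.
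\]

\begin{claim}\label{clm:var}
There is a constant $M$ such that $z_j\le M\eps\,\Theta_p(\eps)$ for all $j$, and
\[
\sum_j\Delta_jz_j\le M\eps^2\,\Theta_p(\eps)\,\phi(a_J).
\]
\end{claim}

\begin{proof}
Only active steps matter. Let $\lambda_j=a_j/s_j$. If $\lambda_j\le1$ then $z_j\le1$, and these steps
contribute at most $\phi(a_J)$ to the sum.

Suppose that $\lambda_j>1$. By the growth condition, Bernoulli's inequality and \eqref{eq:step},
\[
\phi(a_{j-1})\ge(a_{j-1}/a_j)^p\phi(a_j)\ge(1-2Dp/\lambda_j)\,\phi(a_j).
\]
Hence $\Delta_j\le2Dp\,\phi(a_j)/\lambda_j$. Since $\phi(a_j)\le\lambda_j^p\phi(s_j)$, we get
\[
z_j\le2Dp\,\lambda_j^{p-1},\qquad \Delta_jz_j\le(2Dp)^2\lambda_j^{p-2}\phi(a_J).
\]
These $\lambda_j$ lie in $(1,3D/\delta]$, and by \eqref{eq:ratio} each is at least $2^{1/p}$ times the
previous one. So $z_j=O(\eps^{1-p})$. Moreover $\sum_j\lambda_j^{p-2}$ is $O(1)$,
$O(\log(2/\eps))$ or $O(\eps^{2-p})$ according as $p<2$, $p=2$ or $p>2$.
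\end{proof}

\subsection{The bad events}

Let $\theta=1/(8M\eps\,\Theta_p(\eps))$ and $\mu_j=\theta\rho\,2^j/L$. Let
$H_j=C_2\,2^j\log^{1+\gamma}n$ for a large constant $C_2$. Consider a vector $(\Delta_{e,j})_e$ that
arises at step $j$ from some $x$ with $\cR(x)\le L$, and put $Y_j=\sum_e(w_e-1)\Delta_{e,j}$.
The bad event for this vector is
\[
|Y_j|>\theta\sum_e\Delta_{e,j}z_{e,j}+H_j/\mu_j .
\]

\begin{claim}\label{clm:bad}
With high probability no bad event occurs.
\end{claim}

\begin{proof}
By Claim~\ref{clm:var}, $|\mu_j(w_e-1)\Delta_{e,j}|\le\mu_j\Delta_{e,j}/q_e=\theta z_{e,j}\le1$.
Since $e^y\le1+y+y^2$ for $|y|\le1$, and $w_e$ has mean $1$ and variance at most $1/q_e$,
\[
\E\,e^{\pm\mu_jY_j}\le\exp\Big(\mu_j^2\sum_e\Delta_{e,j}^2/q_e\Big)
=\exp\Big(\mu_j\theta\sum_e\Delta_{e,j}z_{e,j}\Big).
\]
By Markov's inequality the bad event has probability at most $2e^{-H_j}$. The vectors at step $j$
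do not depend on the sample, and there are at most $|N_0|\cdots|N_j|=\exp(O(2^j\log^{1+\gamma}n))$
of them. A union bound over these vectors and over $j\le J$ proves the claim.
\end{proof}

\subsection{All potentials are preserved}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Assume that no bad event occurs, and fix $x$ with $\cR(x)\le L$. Let $\Psi=\sum_e\phi_e(a_{e,J})$ and
$\tilde\Psi=\sum_ew_e\phi_e(a_{e,J})$. Then $\tilde\Psi-\Psi=\sum_jY_j$. Claim~\ref{clm:var} and our
choice of $\theta$ give
\[
|\tilde\Psi-\Psi|\le\frac\eps8\Psi+(J+1)\frac{C_2L\log^{1+\gamma}n}{\theta\rho}\le\frac\eps8(\Psi+L),
\]
provided the constant $C$ in $\rho$ is large enough. Both $1/\kappa_e$ and $w_e/\kappa_e$ are at most
$1$, so Claim~\ref{clm:est} yields
\[
\Psi\le\Phi_1,\qquad\tilde\Psi\le\tilde\Phi_1,\qquad
\Phi_A\le\Big(1+\frac\eps8\Big)\Psi+\frac{\eps L}8,\qquad
\tilde\Phi_A\le\Big(1+\frac\eps8\Big)\tilde\Psi+\frac{\eps L}8 .
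\]
Combining these inequalities gives \eqref{eq:tech}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\cR=\cE$ and $r_e=0$. Then \eqref{eq:hyp} says that $\kappa_e\le k_e$.
Theorem~\ref{thm:tech} with accuracy $\eps/3$ gives \eqref{eq:main} whenever $L/2\le\cE(x)\le L$.
Polynomially many values of $L$ cover the range $[L_0,L_1]$. For a homogeneous energy one value
suffices, by scaling $x$, and \eqref{eq:main} is trivial when $\cE(x)=0$.
\end{proof}

\subsection{The size of the sparsifier}\label{sec:size}

Algorithm~\ref{alg:sample} keeps at most $\rho\sum_e1/\kappa_e$ edges in expectation. For $p\le2$,
the $\ell_p$ sensitivities of the rows of a matrix sum to at most its rank (see \cite{WY}). The
weighted incidence matrix of $G$ has rank less than $n$, so Corollary~\ref{cor:p} follows.

For Corollary~\ref{cor:phi}, and again in Section~\ref{sec:flow}, we peel off spanners as in
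\cite{KX}; related constructions for $p$-norm flows appear in \cite{ABKS}. Fix an integer $h\ge1$, and put $s=2h-1$ and $S=n^{1+1/h}+n$. The
\emph{greedy spanner} \cite{ADDJS} scans the edges in a fixed order of nondecreasing length. It adds
$e$ unless the edges already added contain a path of length at most $s\ell_e$ between the ends of
$e$. The result has girth more than $2h$, and hence at most $S$ edges.

Remove the greedy spanner and repeat until no edge is left. Let the \emph{index} $\iota_e$ be the
round in which $e$ is removed. Each earlier round supplies a path for $e$, and $e$ is itself a path. So:
\begin{itemize}
\item[(S1)] The ends of $e$ are joined by $\iota_e$ edge-disjoint paths of length at most $s\ell_e$,
using only $e$ and edges scanned before $e$.
\item[(S2)] At most $jS$ edges have index at most $j$.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:phi}]
Use unit lengths, scan by nonincreasing $u_e$, and take $h=\lceil\log_2n\rceil$, so that $S\le3n$.
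Let $t=|\nabla_ex|$. By Jensen's inequality, a path from (S1) with $i\le s$ edges has energy at least
$u_e\,i\,\phi(t/i)\ge s^{1-p}u_e\phi(t)$. Hence $\kappa_e=s^{1-p}\iota_e$ is at most $k_e$.
Each round has at most $S$ edges, so $\sum_e1/\iota_e=O(n\log n)$.
\end{proof}

\section{The potential-counting theorem}\label{sec:counting}

We now prove Theorem~\ref{thm:count}. Contraction arguments do not apply directly, because a
potential of low energy need not be constant across any edge. We bound a shattering dimension instead.

A set $Z\subseteq\bR^B$ \emph{$t$-shatters} $F\subseteq B$ if there is $g\in\bR^F$ with the following
property: for every $F'\subseteq F$, some $z\in Z$ has $z_e\le g_e$ on $F'$ and $z_e\ge g_e+t$ on
$F\setminus F'$. Let $v(Z,t)$ be the largest size of such a set $F$. We use this form of a theorem of
Rudelson and Vershynin.

\begin{theorem}[{\cite[Section 4]{RV}}]\label{thm:rv}
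There is an absolute constant $c_0\in(0,1)$ such that the following holds. Let $Z\subseteq[-1,1]^B$ with
$|B|\le m$, let $0<t<1/2$ and $0<\gamma<1$, and put $v=v(Z,c_0\gamma t)$. Every subset of $Z$ that is $t$-separated
in the maximum norm has size at most $\exp\big(O(v\log(2m/t)\log^\gamma(2m))\big)$.
\end{theorem}

Throughout this section, $\cR(x)=\sum_f\psi_f(|\nabla_fx|)$ and the hypotheses of
Theorem~\ref{thm:count} hold.

\subsection{Few centers explain a random potential}

The next lemma takes the place of splitting-off. Its proof is a moat-packing argument, of the kind
used for lower bounds in network design \cite{JP}. It is also close in spirit to the isolating cuts of
Li and Panigrahi \cite{LP}.

\begin{lemma}\label{lem:moat}
Let $X$ be a finitely supported random potential with $\E\,\cR(X)\le\alpha K$, and let
$d(u,v)=\E|X_u-X_v|$. Let $F\subseteq B$ be such that $d(u,v)\ge\tau_e$ for every $e=uv\in F$.
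Then there is a set $U\subseteq V$ with $|U|\le\alpha$ such that both ends of each $e\in F$ are within
distance $2\tau_e$ of $U$.
\end{lemma}

\begin{proof}
Note that $d$ is a pseudometric. Start with $U=\emptyset$ and process the edges of $F$ in nondecreasing
order of $\tau_e$, taking the two ends in turn. If an end $u$ of $e$ is at distance at least $2\tau_e$
from every vertex of $U$, add $u$ to $U$ with radius $R_u=\tau_e$. The distance condition holds at
the end, so it remains to bound $|U|$.

By the order of processing, distinct $u,u'\in U$ satisfy $d(u,u')\ge R_u+R_{u'}$. Hence the potentials
\[
y^u_v=\big(R_u-d(u,v)\big)_+\qquad(u\in U)
\]
have disjoint supports. If $u$ was added because of $e$, then $y^u$ equals $\tau_e$ at $u$ and $0$ at
the other end of $e$. So $\cR(y^u)\ge K$ by \eqref{eq:heavy}.

We claim that every pair $a,b\in V$ satisfies
\begin{equation}\label{eq:moat}
\sum_{u\in U}|y^u_a-y^u_b|\le d(a,b).
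\end{equation}
If at most one support meets $\{a,b\}$, this holds because $y^u$ is $1$-Lipschitz. Otherwise $a$ lies
in the support of some $y^u$ and $b$ in that of another $y^{u'}$. The sum is then
\[
R_u+R_{u'}-d(u,a)-d(u',b)\le d(u,u')-d(u,a)-d(u',b)\le d(a,b).
\]
Now use superadditivity of $\psi_f$, then \eqref{eq:moat}, then Jensen's inequality:
\[
|U|\,K\le\sum_{u\in U}\cR(y^u)\le\sum_{f=ab}\psi_f\big(d(a,b)\big)\le\E\,\cR(X)\le\alpha K.\qedhere
\]
\end{proof}

\subsection{The shattering dimension}

Let $Z=\{(\nabla_ex/\tau_e)_{e\in B}:\cR(x)\le\alpha K\}$. This set is convex and symmetric.

\begin{lemma}\label{lem:dim}
$v(Z,160)\le16\alpha$.
\end{lemma}

\begin{proof}
Suppose that $Z$ $160$-shatters a set $F$ of size $j>16\alpha$, with levels $g$. The convex hull of
the shattering points, projected to $\bR^F$, contains the box $\prod_e[g_e,g_e+160]$. Indeed, for any
linear functional, one of those points has value at least the maximum over the box.
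By symmetry and convexity, the projection of $Z$ contains $[-80,80]^F$. So for every
$\sigma\in\{\pm1\}^F$ there is a potential $x^\sigma$ with
\[
\cR(x^\sigma)\le\alpha K\qquad\text{and}\qquad\nabla_ex^\sigma=80\,\sigma_e\tau_e\quad(e\in F).
\]

Apply Lemma~\ref{lem:moat} to $X=x^\sigma$ with $\sigma$ uniformly random. For $e=uv\in F$, fix
$u',v'\in U$ within distance $2\tau_e$ of $u$ and $v$, and put
\[
W_e=\frac{X_{u'}-X_{v'}}{80\,\tau_e}.
\]
Then $\E|W_e-\sigma_e|\le1/20$. By Markov's inequality, at least half of all $\sigma$ have
$\|W-\sigma\|_1\le j/10$. For these $\sigma$, the sets $\{e:W_e>0\}$ and $\{e:\sigma_e=1\}$ differ in at
most $j/10$ elements.

The vector $W$ is a fixed linear function of $(X_u)_{u\in U}$, so it lies in a fixed subspace of
dimension at most $\alpha<j/10$. The positive supports of vectors in such a subspace have
VC-dimension at most $\alpha$. By the Sauer--Shelah lemma there are at most
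$\sum_{i\le j/10}\binom ji\le2^{0.47j}$ of them. The same sum bounds the number of sets within
distance $j/10$ of a given one. Therefore $2^{j-1}\le2^{0.94j}$, which is false because $j\ge17$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
First, $Z\subseteq[-\alpha,\alpha]^B$. For if $|\nabla_ex|=\lambda\tau_e$ with $\lambda\ge1$, then
$\cR(x)\ge\lambda\cR(x/\lambda)\ge\lambda K$.

Let $C_1=320/(c_0\gamma)$. If $\alpha\le C_1$, take $N=\{0\}$. Otherwise apply Theorem~\ref{thm:rv} to
$Z/\alpha$ with $t=C_1/(2\alpha)<1/2$. Here $c_0\gamma t=160/\alpha$, so $v\le16\alpha$ by
Lemma~\ref{lem:dim}. A maximal $t$-separated subset of $Z/\alpha$ therefore has the required size, and every
point of $Z/\alpha$ is within distance $t$ of it. Let $N$ contain one potential for each of its points.
\end{proof}

\section{Sparsifiers for minimum-cost flow}\label{sec:flow}

In this section we prove Theorem~\ref{thm:flow}. Replace each edge by $u_e$ parallel copies, so
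that $u$ is the all-ones vector on $m\le\poly(n)$ edges. We may assume that $h\le\lceil\log_2n\rceil$.
We fix $\gamma=1/2$, and keep the notation $s=2h-1$, $S$ and $\iota_e$ of Section~\ref{sec:size}.

For capacities $c:E\to\bR_+$ and $a\ge0$, consider the energy
\[
\cD^c_a(x)=\sum_ec_e\big(|\nabla_ex|-a\ell_e\big)_+ .
\]
It is linear in $c$ and nonincreasing in $a$. For $F\subseteq E$ we write $\cD^F_a$ when $c$ is the
indicator vector of $F$. For $a>0$, linear programming duality gives
\begin{equation}\label{eq:dual}
a\cdot\cost_c(b)=\sup_x\big(\langle b,x\rangle-\cD^c_a(x)\big).
\end{equation}
So it suffices to find $w$ such that, with $\beta=As$,
\begin{equation}\label{eq:goal}
\cD^E_\beta(x)\le(1+\eps)\cD^w_1(x)\quad\text{and}\quad\cD^w_\beta(x)\le(1+\eps)\cD^E_1(x)
\qquad\text{for all }x.
\end{equation}

\subsection{Sampling by short paths}

Say that $c$ \emph{supports $e$ at level $\kappa$} if $\kappa$ units of flow can be sent between the
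ends of $e$, within the capacities $c$, along paths of length at most $s\ell_e$.
Let $\rho(\eta)=C\eta^{-2}\log^{5/2}n$, with $C$ large.

\begin{lemma}\label{lem:short}
Let $c$ have entries at most $\poly(n)$ and support each $e\in F$ at level $\kappa_e$. Let
$1/\poly(n)\le\eta\le1/2$, and let $w$ be the output of $\mathrm{Sample}(F,\kappa,\rho(\eta))$.
With high probability, every $x$ satisfies
\[
\cD^w_\beta\le(1+\eta)\cD^F_s+\eta\,\cD^c_1
\qquad\text{and}\qquad
\cD^F_\beta\le(1+\eta)\cD^w_s+\eta\,\cD^c_1 .
\]
\end{lemma}

\begin{proof}
As before we may delete the edges with $q_e=1$, so $\kappa_e\ge1$. A path $P$ of length at most
$s\ell_e$ between the ends of $e$ satisfies
\[
\sum_{f\in P}(|\nabla_fx|-a\ell_f)_+\ge(|\nabla_ex|-as\ell_e)_+ .
\]
Summing over the flow paths shows that \eqref{eq:hyp} holds with $\phi_e(t)=t$, $\cR=\cD^c_a$ and
$r_e=as\ell_e$. We use this for $a=1$ and for $a=0$, applying Theorem~\ref{thm:tech} with accuracy $\eta/2$.

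Since $w_e\le\kappa_e\le\poly(n)$, there is a bound $Q=\poly(n)$ on each of $\cD^w_0-\cD^w_s$,
$\cD^F_0-\cD^F_s$ and $\cD^c_0-\cD^c_1$, valid for every sample and every $x$. There are three ranges.
\begin{itemize}
\item If $\cD^c_1(x)\le1$, then $|\nabla_ex|\le s\ell_e+1\le\beta\ell_e$ for all $e\in F$. Both left sides vanish.
\item If $1\le\cD^c_1(x)\le6Q/\eta$, use the case $a=1$ with $O(\log n)$ dyadic values of $L$.
\item If $\cD^c_1(x)\ge6Q/\eta$, use the case $a=0$, which is homogeneous and so needs only one value
of $L$. It gives $\cD^w_0\le(1+\eta/2)\cD^F_0+(\eta/2)\cD^c_0$, and the same with $w$ and $F$
exchanged. Changing the subscripts on the right to $s$ and $1$ costs at most $3Q\le(\eta/2)\cD^c_1$.
The left sides only decrease when their subscripts become $\beta$.\qedhere
\end{itemize}
\end{proof}

\subsection{The construction}

Lemma~\ref{lem:short} with $c=u$ gives the second inequality in \eqref{eq:goal}. For the first, the
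supporting paths must lie in the sparsifier itself. Halving the graph repeatedly would provide
such paths, but the loss in length would accumulate over the rounds. We therefore build a sparse
supporting network first, and then sample all the edges in one round.

\begin{algorithm}
\textbf{procedure} SparsifyFlows($G$, $\ell$, $h$, $\eps$)\\
\textbf{input:} a unit-capacity multigraph with lengths $\ell$\\
\textbf{output:} capacities $w:E\to\bR_+$\\
Let $\eta=\eps/3$, $\rho_0=\rho(1/2)$ and $I=\lceil\log_2m\rceil+1$\\
For $i=0,\dots,I-1$\\
\hspace*{1.5em} Let $F_i=\{e:\iota_e\ge\rho_02^i\}$, and sample its edges with probability $2^{-i}$\\
\hspace*{1.5em} Let $T_i$ be the greedy spanner of the sample\\
\hspace*{1.5em} Call $e\in F_i$ \emph{$i$-covered} if $T_i$ joins its ends by a path of length at most $s\ell_e$\\
Let $c=\frac1{2I}\sum_i2^i\mathbf 1_{T_i}$\\
For each edge $e$ that is covered at some level\\
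\hspace*{1.5em} Let $\kappa_e=2^{i}/(2I)$, where $i$ is the largest such level\\
Sample these edges by Algorithm~\ref{alg:sample} with $\rho(\eta)$, obtaining $w'$\\
Set $w'_e=1$ on all other edges, and return $w=w'+\eta c$
\caption{A sparsifier for minimum-cost flow.}\label{alg:flow}
\end{algorithm}

\begin{claim}\label{clm:correct}
With high probability, the output of Algorithm~\ref{alg:flow} satisfies \eqref{eq:goal}.
\end{claim}

\begin{proof}
By (S1), $u$ supports every edge of $F_i$ at level $\rho_02^i$. Apply Lemma~\ref{lem:short} with
accuracy $1/2$ to the sample of $F_i$, which contains $T_i$. This gives
$2^i\cD^{T_i}_\beta\le2\cD^E_1$. Summing over $i$, we obtain $\cD^c_\beta\le\cD^E_1$.

Now condition on the spanners $T_i$. A covered edge $e$ is supported at level $\kappa_e$ by $c$,
through its path in $T_i$. It is also supported at that level by $u$, since $\kappa_e\le\iota_e$.
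So Lemma~\ref{lem:short} applies twice to the final sample. Adding the uncovered edges to both
sides preserves its inequalities, and we get
\[
\cD^{w'}_\beta\le(1+2\eta)\cD^E_1,\qquad
\cD^E_\beta\le(1+\eta)\cD^{w'}_1+\eta\,\cD^c_1 .
\]
Hence $\cD^w_\beta\le(1+3\eta)\cD^E_1$ and $\cD^E_\beta\le(1+\eta)\cD^w_1$.
\end{proof}

\begin{claim}\label{clm:size}
The support of $w$ has expected size $O(S\log^7n/\eps^2)$.
\end{claim}

\begin{proof}
Let $n_i$ be the number of edges of $G$ that are not $i$-covered, and put $n_I=m$. We bound
$\E\,n_i$ by the deferred-decision argument of Karger, Klein and Tarjan \cite{KKT}.
Scan $F_i$ in the greedy order, tossing each edge's coin only when it is reached. Call an edge
\emph{light} if the current spanner has no path of length at most $s\ell_e$ between its ends.
Every edge of $F_i$ that is not light is $i$-covered. A light edge joins $T_i$ with probability
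$2^{-i}$, and $|T_i|\le S$. So the expected number of light edges is at most $2^iS$.
By (S2), at most $\rho_02^iS$ edges lie outside $F_i$. Thus $\E\,n_i\le2\rho_02^iS$, and this
bound also holds for $i=I$.

An edge whose largest level is $i$ is counted in $n_{i+1}$, and is kept with probability at most
$2I\rho(\eta)2^{-i}$. The spanners $T_i$ have at most $IS$ edges in total. The expected size is
therefore at most
\[
IS+\E\,n_0+\sum_{i<I}2I\rho(\eta)2^{-i}\,\E\,n_{i+1}=O\big(I^2\rho_0\,\rho(\eta)\,S\big).\qedhere
\]
\end{proof}

The two claims and \eqref{eq:dual} prove Theorem~\ref{thm:flow}. The same subgraph serves for every
convex energy.

\begin{corollary}\label{cor:universal}
If \eqref{eq:goal} holds, then every edge function $\phi$ and every potential $x$ satisfy
\[
\sum_ew_e\,\beta\ell_e\,\phi\Big(\frac{|\nabla_ex|}{\beta\ell_e}\Big)
\le(1+\eps)\sum_eu_e\,\ell_e\,\phi\Big(\frac{|\nabla_ex|}{\ell_e}\Big),
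\]
and the same inequality holds with $u$ and $w$ exchanged.
\end{corollary}

\begin{proof}
Scaling $x$ in \eqref{eq:goal} gives $\cD^w_{\beta a}\le(1+\eps)\cD^u_a$ for all $a>0$, and by
continuity for $a=0$. Every edge function has the form $\phi(t)=\int(t-a)_+\,d\nu(a)$ for a
nonnegative measure $\nu$ on $[0,\infty)$. Integrate against $\nu$. The other inequality is symmetric.
\end{proof}

\appendix
\section{Examples for the limits of sparsification}\label{app:limits}

\paragraph{Directed graphs.}
Take vertices $a,b,v_1,\dots,v_{k^2}$. Add the arc $ab$ and all arcs $bv_i$ with weight $k$, and all arcs
$av_i$ with weight $1$. Every directed cut containing a unit arc has weight more than $k$.
Sample the unit arcs with probability $\rho/k$, where $1\le\rho=o(k)$, and keep the others. Let $U$ be
the set of heads of the sampled arcs, so that typically $|U|=\Theta(\rho k)$. The cut entering
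$U\cup\{b\}$ has weight $k+|U|=\Theta(\rho k)$ before sampling and $k+k|U|/\rho=\Theta(k^2)$
afterwards. So oversampling $\Omega(\sqrt n)$ is needed. The edge functions here are convex but not even.

\paragraph{Hypergraphs.}
Take a perfect matching of $k^2$ unit edges, together with one hyperedge of weight $k$ containing
every vertex. All cuts have weight at least $k$. Sample the matching as above, and let $U$ contain
one end of each sampled edge. The same calculation applies to the cut defined by $U$.

\paragraph{Stretch.}
For every fixed $\beta$ there are graphs with girth more than $\beta+1$ and $n^{1+\Omega(1/\beta)}$ edges
(see \cite{ADDJS}). Give their edges unit lengths and capacities. One unit of flow between the ends of an
edge costs $1$. If that edge is removed, the flow costs more than $\beta$, whatever capacities the other
edges receive. So no edge can be dropped, and sparsifiers with $\tilde O(n^{1+1/h})$ edges must allow
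stretch $\Omega(h)$.

\end{document}
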